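\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\kk{\mathbf k}
\DeclareMathOperator\Bir{Bir}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\Tr{Tr}

\title[The ordinal of dynamical degrees in every dimension]{The ordinal of dynamical degrees\\ of birational maps in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
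\keywords{Dynamical degree, Cremona group, ordinals}

\begin{document}

\begin{abstract}
We prove that the first dynamical degrees of the rational self-maps of any complex projective variety form a well ordered set. For the birational maps of $\PP^n$, the ordinal of this set is $\omega^\omega$ if $n=2,3$, and $\omega^{\omega^2}$ if $n\geq4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective variety of dimension $n$ with an ample divisor $H$. The complexity of a dominant rational map $f\colon X\dashrightarrow X$ is measured by its (first) dynamical degree
\[\lambda(f)=\lim_{j\to\infty}\big(f^{j*}H\cdot H^{n-1}\big)^{1/j}.\]
For a set $\mathcal S$ of such maps, let $\Lambda(\mathcal S)\subset\R$ be the set of their dynamical degrees. Two questions describe how this set lies in the real line. Is it well ordered, so that it never accumulates from the right? If so, which ordinal records its accumulation from the left?

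Both have been answered for $\Bir(\PP^2)$. Blanc and Cantat \cite{BC} proved that $\Lambda(\Bir(\PP^2))$ is well ordered, and Bot \cite{Bot} showed that its ordinal is $\omega^\omega$, where $\omega$ is the order type of the natural numbers. These results rest on the Weyl group and on hyperbolic geometry, which are special to surfaces. In higher dimension $\lambda(f)$ can be transcendental \cite{BDJK}. Xie \cite{Xie} proved that dynamical degrees are lower semicontinuous in every dimension. This gives well ordering for maps of bounded degree, but it does not compare maps of different degrees. We answer both questions for all Cremona groups.

\begin{theorem}\label{main}
For every $n$, the set $\Lambda(\Bir(\PP^n))$ is well ordered. Its ordinal is $\omega^\omega$ for $n=2,3$, and $\omega^{\omega^2}$ for every $n\geq4$.
\end{theorem}

Thus the ordinal grows exactly once after the plane, in dimension four. From there on, bounded intervals can contain points of infinite Cantor--Bendixson rank. The upper bound needs neither invertibility nor rationality.

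\begin{theorem}\label{upper}
Let $\mathcal S$ be the set of all dominant rational self-maps of a fixed complex projective variety, or of all rationally connected complex varieties of a fixed dimension. Then $\Lambda(\mathcal S)$ is well ordered, of ordinal at most $\omega^{\omega^2}$.
\end{theorem}

In particular, $\Lambda(\mathcal S)$ has a gap to the right of each real number. At $1$, this answers the gap question in the introduction of \cite{Xie} for the first dynamical degree of these maps. We make no assumption such as $\lambda_1^2>\lambda_2$ on the other dynamical degrees.

The new ordinal comes from fibrations. A map which preserves a fibration induces a \emph{twisted} map on the generic fibre, in the sense of Abboud and Xie \cite{AX}. Loci of special twisted maps are defined by difference equations, and their Noetherian rank can be infinite. For the upper bound, we show that a dynamical degree below a given $\mu$ comes from a twisted map of bounded complexity, with finitely many exceptions. This plays the role of \cite[Theorem C]{BC}. Birkar's boundedness theorems replace the Weyl group, and reduce the problem to maps which are \'etale outside an invariant divisor. For those maps we find either an eigenvaluation or a logarithmic form which detects $\lambda(f)$. Eigenvaluations and their construction by fixed point theorems go back to Favre and Jonsson \cite{FJ}. In higher dimension they were obtained under the hypothesis $\lambda_1^2>\lambda_2$ in \cite{DF,AX}. Our logarithmic forms come from a Bochner formula in the style of Garland \cite{Gar}, suggested by the hard Lefschetz theorem of \cite{DPS}.

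For the lower bound we give explicit birational maps of $\PP^4$. As in \cite{Bot}, the parameters are the times at which certain singular orbits return to a special position. Here one orbit can have arbitrarily many independent return times. We compute degrees by counting zeros and poles on a line, following Halburd \cite{Hal}, and obtain $\lambda(f)$ from a power series equation, as in \cite{BDJ}.

Section~\ref{above} proves the upper bounds. Section~\ref{arith} studies some auxiliary power series, and Section~\ref{below} realises their roots as dynamical degrees. The last two sections do not depend on the proofs in Section~\ref{above}. We use the standard results of \cite{KM,Laz} freely, and linear equivalence of $\Q$-divisors means $\Q$-linear equivalence.

\section{Bounding from above}\label{above}

\subsection{Twisted maps of bounded complexity}

A \emph{system} $(X,f)$ consists of a projective variety $X$ over an algebraically closed field $\kk\supset\C$ and an endomorphism $f^*$ of the field $\kk(X)$ which restricts to an automorphism $\sigma$ of $\kk$. So $f$ is a dominant rational self-map of the scheme $X$, and an ordinary one if $\sigma=\mathrm{id}$. Nef divisors are pulled back on resolutions. We write $D\preceq D'$ if $D'-D$ is pseudo-effective on a common model. Put $d_p(j)=(f^{j*}H)^p\cdot H^{n-p}$. The limits $\lambda_p=\lim d_p(j)^{1/j}$ exist, are birational invariants and are log-concave in $p$. Moreover $d_1$ is submultiplicative up to a constant \cite{Dang,AX}.

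An \emph{invariant fibration} is an $f^*$-stable field $\kk\subsetneq\mathbb L\subsetneq\kk(X)$ which is algebraically closed in $\kk(X)$. Its base and its geometric generic fibre are systems of smaller dimension. By \cite[Theorem B]{AX},
\begin{equation}\label{product}
\lambda(f)=\max\big(\lambda(\text{base}),\lambda(\text{fibre})\big).
\end{equation}

We argue with sequences of objects. The index is suppressed, and statements are meant for almost all indices with respect to a fixed non-principal ultrafilter. An object has \emph{complexity} at most $d$ if it is given by at most $d$ polynomials of degree at most $d$ in at most $d$ variables. For a system this refers to $X$ and to the images under $f^*$ of the coordinates, and it puts no condition on $\sigma$. A sequence is \emph{bounded} if its complexity is bounded. Equivalently, it comes from one object, its \emph{limit}, over the ultraproduct $\kk_\infty$. By spreading out, bounded objects have bounded resolutions, Albanese maps and maximal rationally connected fibrations. Their intersection numbers and Betti numbers are those of the limit. Bounded varieties come with a bounded very ample divisor, which defines degrees. For a $\Q$-divisor, \emph{bounded degree} says nothing about denominators. The letter $C$ denotes constants independent of the index.

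The first lemma is Xie's argument \cite{Xie}, which also applies to twisted maps.

\begin{lemma}\label{lsc}
Let $(X,f)$ be a bounded sequence of systems with limit $f_\infty$. If $\lambda'<\lambda(f_\infty)$, then $\lambda(f)\geq\lambda'$.
\end{lemma}
\begin{proof}
We first work with $f_\infty$, and may assume $\lambda=\lambda(f_\infty)>1$. Let $p$ be maximal with $\lambda_p=\lambda^p$, and put $\lambda_{n+1}=0$. Choose $c$ with $\lambda\lambda_{p+1}/\lambda_p<c<\lambda^2$. We may assume $\lambda'>\sqrt c$. Put $H_j=f^{j*}H$ and $N=H_{2m}+c^mH$. Then $N^n\geq(\lambda^{2p}c^{n-p})^{m+o(m)}$. The higher Siu inequality of \cite{Dang}, relative to $H_m$, gives
\[H_{2m}^q\cdot H_m\cdot H^{n-1-q}\leq C\,d_q(m)\,d_{q+1}(m).\]
The number $\lambda_q\lambda_{q+1}c^{n-1-q}$ is largest for $q=p-1$, so $N^{n-1}\cdot H_m\leq(\lambda^{2p-1}c^{n-p})^{m+o(m)}$. Hence for some large $m$ we have $N^n>2n\lambda'^m N^{n-1}\cdot H_m$ and $d_1(m)>\lambda'^md_1(0)$.

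These two inequalities then hold for $f$. Siu's inequality gives $2\lambda'^mH_m\preceq H_{2m}+\lambda'^{2m}H$. Pulling back by $f^{jm}$ shows that the sequence $d_1(jm)/\lambda'^{jm}$ is convex. It increases at the first step, so it is increasing.
\end{proof}

\begin{proposition}\label{noether}
The dynamical degrees of the systems of complexity at most $d$ form a well ordered set of ordinal less than $\omega^{\omega^2}$. For the systems with $\sigma=\mathrm{id}$, the ordinal is less than $\omega^\omega$.
\end{proposition}
\begin{proof}
Let $c\in\kk^N$ be the vector of coefficients of a system. The prime ideal $\mathfrak p$ of polynomial relations over $\Q$ between $c,\sigma c,\sigma^2c,\dots$ determines all degrees of iterates. The transcendence degree of $\Q(c,\dots,\sigma^{j-1}c)$ has non-increasing increments. So it equals $aj+b$ for large $j$, with $0\leq a\leq N$ and $b\geq0$. Call $\omega a+b$ the \emph{rank}. Enlarging $\mathfrak p$ strictly lowers the rank.

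Take a sequence of such systems. The ideal $\mathfrak p_\infty$ of the limit consists of the polynomials lying in almost all $\mathfrak p$. By the basis theorem of Ritt and Raudenbush \cite{RR}, it is the perfect difference ideal generated by a finite set. Hence $\mathfrak p_\infty\subset\mathfrak p$. Flatness of $X$ and dominance of $f$ persist where some polynomial $h\notin\mathfrak p_\infty$ does not vanish. We have $h\notin\mathfrak p$, so no shift of $h$ lies in $\mathfrak p$. Thus, for all $j$ simultaneously, the graph of $f^j$ is a component of a specialisation of the graph of $f_\infty^j$. This gives $\lambda(f)\leq\lambda(f_\infty)$. By Lemma~\ref{lsc}, $\lambda(f)$ tends to $\lambda(f_\infty)$. Finally, if $\lambda(f)\neq\lambda(f_\infty)$, then $f$ has smaller rank than $f_\infty$.

Our set is therefore compact and contains no strictly decreasing sequence. By transfinite induction, every point of its $\alpha$-th derived set is attained by a system of rank at least $\alpha$. The derived set of order $\omega(N+1)$ is thus empty, and the ordinal is less than $\omega^{\omega(N+1)}$. If $\sigma=\mathrm{id}$, all ranks are at most $N$, and the ordinal is less than $\omega^{N+1}$.
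\end{proof}

\subsection{Bounded models of rationally connected varieties}

Valuations are real and trivial on $\kk$, and $f_*v=v\circ f^*$. We write $A_Y$ and $A_{Y,B}$ for log discrepancies. If $Y$ is smooth and $\Gamma\geq0$, then
\begin{equation}\label{izumi}
v(\Gamma)\leq\max_{y}\operatorname{mult}_y(\Gamma)\,A_Y(v)\leq\deg(\Gamma)\,A_Y(v).
\end{equation}
A \emph{form} $\Omega$ is a formal root of a non-zero rational pluricanonical form. The function $A_\Omega(v)=A_Y(v)+v(\dv_Y\Omega)$ does not depend on the model $Y$, and $A_{f^*\Omega}=A_\Omega\circ f_*$. In this subsection all valuations are divisorial, and snc means simple normal crossing.

\begin{lemma}\label{approx}
Let $Y$ be smooth and bounded, let $\dv_Y\Omega$ be a difference of effective divisors of bounded degree, and fix $\eta>0$. There are a bounded smooth model $Y'\to Y$, a bounded snc divisor $\sum E_i$ containing its exceptional locus, and bounded numbers $e_i$ such that $g(v)=A_{Y'}(v)+\sum e_iv(E_i)$ satisfies $|A_\Omega-g|\leq\eta A_Y$.
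\end{lemma}
\begin{proof}
Let $\Gamma\geq0$ have bounded degree, and fix an integer $l>2/\eta$. By Nadel vanishing, the multiplier ideal $\mathcal J(l\Gamma)$ is globally generated after a bounded twist, so it is bounded. Its definition and subadditivity give $lv(\Gamma)-A_Y(v)\leq v(\mathcal J(l\Gamma))\leq lv(\Gamma)$. Apply this to both divisors, and take a bounded log resolution of the two ideals.
\end{proof}

We need two results of Birkar. Fix the dimension and $\epsilon>0$.
\begin{itemize}
\item[(B1)] \cite[Theorems 1.1 and 1.8]{BAB} The $\epsilon$-lc Fano varieties $\Phi$ are bounded. There is a rational $\tau\in(0,1)$ such that, if $(\Phi,B)$ is $\epsilon$-lc and $B,\Gamma\sim-K_\Phi$ are effective, then $(\Phi,B+\tau\Gamma)$ is klt.
\item[(B2)] \cite[Theorem 1.1]{Bir} There is a rational $\delta\in(0,1)$ with the following property. Let $X\to Z$ be a contraction and $(X,B)$ an $\epsilon$-lc pair, with $K_X+B\sim0$ over $Z$ and $-K_X$ big over $Z$. Then the discriminant of the canonical bundle formula has coefficients at most $1-\delta$ on every model of $Z$.
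\end{itemize}

\begin{proposition}\label{model}
Let $(W,B)$ be a sequence of terminal pairs of dimension $n$. Assume that $W$ is smooth and projective, $B$ is a big $\Q$-divisor with coefficients at most $1-\epsilon$, and $K_W+B$ is pseudo-effective. Assume also that $W$ has a very free rational curve $\gamma$ with $(K_W+B)\cdot\gamma\leq C$. Then there exist:
\begin{itemize}
\item a bounded smooth birational model $Y$ on which the transform $B_Y$ has bounded degree;
\item a form $\Omega$ with $\dv_W\Omega+B\geq0$ and $A_Y\leq CA_\Omega$.
\end{itemize}
\end{proposition}
\begin{proof}
We use induction on $n$. Let $t\leq1$ be minimal with $K_W+tB$ pseudo-effective. If $t\leq1/2$, then $2\leq-K_W\cdot\gamma\leq tB\cdot\gamma\leq2t(K_W+B)\cdot\gamma$. So $t\geq1/C$. By \cite{BCHM}, $t$ is rational and $(W,tB)$ has a minimal model $(X,B_X)$. There is a contraction $\pi\colon X\to Z$ with $K_X+B_X\sim\pi^*D$, where $D$ is ample and effective and $m=\dim Z<n$.

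From now on we pass freely to log resolutions of $W$, keeping the strict transform of $B$. This only adds exceptional divisors with positive coefficients to $K_W+tB$, and a general deformation of $\gamma$ misses them. We omit pullbacks from the notation. For a prime divisor $S$ over $X$, let $B(S)$ be its coefficient in $B$, and put $F(S)=A_{X,B_X}(S)-1+tB(S)\geq0$. Then
\begin{equation}\label{fixed}
K_W+tB\sim D+\textstyle\sum_{S\subset W}F(S)S.
\end{equation}

\emph{Step 1: the base.} If $m=0$, skip this step and put $Z_0=Z$ and $G=0$. For a prime divisor $P$ over $Z$, let $S$ run over the divisors for which $\ord_S$ restricts to a positive multiple $m_S\ord_P$. Put
\[a(P)=\min A_{X,B_X}(S)/m_S,\qquad\varphi(P)=\min F(S)/m_S.\]
Then $a-1\leq\varphi\leq a$. For $P\subset Z$ we have $a(P)\leq1$ and $\varphi(P)=0$. On a high smooth model $Z'$ of $Z$, the canonical bundle formula \cite{Amb} reads $K_{Z'}+\sum(1-a(P))P+M\sim D$. Here $M$ is nef, and $a$ is the log discrepancy of the sub-pair. By (B2), $a\geq\delta$. Define
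\[b=\max(0,\,1-a+\delta\varphi/2),\qquad e=b-1+a=\max(a-1,\,\delta\varphi/2).\]
Then $b\leq1-\delta/2$ and $\delta\varphi/2\leq e\leq\varphi$. Also $b(P)=0$ if $a(P)\geq1+\delta$. So only finitely many $P$ have $b(P)>0$, by \cite[Proposition 2.36]{KM}. Choose $Z'$ so that these are disjoint smooth divisors on it. Put $B_0=\sum b(P)P$ and $E=\sum_{P\subset Z'}e(P)P$. The divisor $E$ is exceptional over $Z$. For $P$ exceptional over $Z'$ we have
\[e(P)\geq a(P)-1=A_{Z',B_0}(P)-1+\ord_PE\geq\tfrac\delta4A_{Z'}(P)+\ord_PE.\]

Since $M+D$ is nef and big, there is an effective $N\sim M+D$ whose multiplicities are at most $\delta/10$. Put $B'=B_0+N$. Then $(Z',B')$ is terminal, $B'$ is big with coefficients at most $1-\delta/4$, and $K_{Z'}+B'\sim2D+E$. Since $\ord_PE\leq e(P)\leq\varphi(P)$ for all $P$, formula \eqref{fixed} gives $K_{Z'}+B'\preceq2(K_W+tB)$. So the image of $\gamma$ is a very free curve of bounded degree for $K_{Z'}+B'$.

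By induction we obtain a bounded model $Z_0$, with very ample divisor $J$, and a form $\Omega'$. Let $D_{Z_0}$ be the pushforward of $D$ from a common resolution. Then $K_{Z_0}+B'_{Z_0}\sim2D_{Z_0}+\sum_{P\subset Z_0}e'(P)P$. Here $e'(P)$ equals $e(P)$ if $P\subset Z'$, and $e(P)-\ord_PN\geq e(P)/2$ otherwise. Hence
\begin{equation}\label{basedeg}
D_{Z_0}+\textstyle\sum_{P\subset Z_0}\varphi(P)P\quad\text{has bounded degree.}
\end{equation}
As $E$ is exceptional, $\dv_{Z'}\Omega'+B'=G+E$ for an effective $G\sim2D$ on $Z$. Therefore
\begin{equation}\label{baseklt}
A_{Z_0}(P)\leq CA_{\Omega'}(P)\leq C\big(a(P)+\ord_PG\big).
\end{equation}

\emph{Step 2: a bounded model.} We may assume that $W\to Z_0$ is a morphism. Its general fibre has a good minimal model, so $(W,tB)$ has one over $Z_0$ \cite[Theorem 2.12]{HX}. Call it $(X_1,B_1)$. There are a contraction $X_1\to Z_1$ and a birational morphism $Z_1\to Z_0$ with $K_{X_1}+B_1\sim D_1$, where $D_1$ is a divisor on $Z_1$ which is ample over $Z_0$. The generic fibres of $X_1$ and $X$ are isomorphic in codimension one, so $B_1$ is big over $Z_1$. Passing to the relative anticanonical model, we may assume that $-K_{X_1}$ is ample over $Z_1$. Let $\Phi$ be the generic fibre. It is an $\epsilon$-lc Fano variety, so $-lK_\Phi$ is very ample for a bounded $l$.

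By \eqref{fixed}, the pushforward of $D_1$ to $Z_0$ is equivalent to the divisor in \eqref{basedeg}. By the negativity lemma, $CJ-D_1$ is equivalent to an effective divisor. We make two claims.

\emph{(a) For each fixed $k$, the volume of $-K_{X_1}+kJ$ is bounded.} This is (B1) if $m=0$. Otherwise, let $0\leq\Gamma\sim-K_{X_1}+kJ$ vanish to order $s$ along the fibre over a general point $z$. Cut $Z_0$ by $m-1$ general members of $|J|$ through $z$, and restrict everything to the resulting curve. The boundary $(1-\tau)B_1+\tau\Gamma$ is klt on the generic fibre by (B1). Its adjoint divisor is the pullback of $(1-\tau)D_1+(\tau k+m-1)J$, which has bounded degree. In the canonical bundle formula, the discriminant is effective with coefficient at least $\tau s$ at $z$, and the moduli part has non-negative degree. So $s\leq C$. Filtering sections by their order along the fibre gives $\vol(-K_{X_1}+kJ)\leq\binom nmC^m\vol(-K_\Phi)$.

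\emph{(b) For a bounded $k$, the sections of $-lK_{X_1}+kJ$ span $H^0(\Phi,-lK_\Phi)$ over $\kk(Z)$.} By (B1), the pair $(X_1,(1+\tau)B_1)$ is klt on the generic fibre. Take its crepant pullback to a log resolution $V$. Discard the negative part and the vertical components of coefficient at least $1$. This gives a klt pair whose canonical model over $Z_0$ exists \cite{BCHM} and has generic fibre $\Phi$. By the cone theorem, its log canonical divisor plus $(2n+1)J$ is ample on that model. We have $K_{X_1}+(1+\tau)B_1\sim-\tau K_{X_1}+(1+\tau)D_1$. Enlarging $V$ and using the negativity lemma, we obtain
\[-K_{X_1}+k_0J\sim N_0+R\]
on $V$, where $k_0$ is a bounded integer, $N_0$ is nef and big, and $R\geq0$ is vertical. We may assume that all supports are snc. Consider the direct image on $Z_0$ of
\[K_V+\lceil(l+1)(-K_{X_1}-R)\rceil+((l+1)k_0+m)J.\]
It is $0$-regular by Kawamata--Viehweg vanishing, hence globally generated. Its generic fibre is $H^0(\Phi,-lK_\Phi)$, because $\Phi$ is klt. Pushing the sections down to $X_1$ proves (b).

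Let $H$ be the sum of $J$ and the moving part of the system in (b), which we may assume free on $W$. It defines a birational morphism $W\to Y_0$, where $Y_0\to Z_0$ has generic fibre $\Phi$. By (a), the volume of $N_1=K_W+tB+(2n+2)H$ is bounded. On a minimal model of $(W,tB)$ over $Y_0$, the divisor $N_1-H$ is nef by the cone theorem. Hence $H^n\leq N_1\cdot H^{n-1}\leq\vol(N_1)$. So $Y_0$ is bounded. Since $K_W\cdot H^{n-1}\geq-(n-1)H^n-2$ and $t\geq1/C$, the number $B\cdot H^{n-1}$ is bounded too. Let $Y\to Y_0$ be a bounded log resolution. The coefficients of $B$ are at most $1$, so $B_Y$ has bounded degree.

\emph{Step 3: the form.} Choose $\Omega$ with $\dv_X\Omega=G/2-B_X$. Then $\dv_W\Omega+tB\geq0$ by \eqref{fixed}. So $\dv_Y\Omega$ is a difference of effective divisors of bounded degree. We have $A_\Omega(v)=A_{X,B_X}(v)+v(G)/2$. Let $\bar v$ be the restriction of $v$ to $\kk(Z)$. By \eqref{baseklt}, $A_{Z_0}(\bar v)\leq CA_\Omega(v)$. If $\bar v$ is trivial, then (B1) with $\Gamma=B_1$ gives $A_\Omega(v)\geq cA_Y(v)$, where $c=\epsilon\tau/(1+\tau)$.

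Apply Lemma~\ref{approx} with $\eta=c/3$, and write
\[g(v)-(c-\eta)A_Y(v)=(1-c+\eta)A_{Y'}(v)+\textstyle\sum e_i'v(E_i).\]
The $e_i'$ are bounded, and this function is non-negative at each horizontal $E_i$. Since $A_{Y'}(v)\geq\sum v(E_i)$, it is at least $-C\sum_{E_i\text{ vertical}}v(E_i)$. The vertical $E_i$ lie over a bounded divisor of $Z_0$. By \eqref{izumi}, the last sum is at most $CA_{Z_0}(\bar v)\leq CA_\Omega(v)$. Thus $(c-2\eta)A_Y\leq CA_\Omega$.
\end{proof}

On a smooth model $Y$, let $R_j\sim K_Y-f^{j*}K_Y$ be the ramification divisor of $f^j$. For a prime divisor $S\subset Y$ we have $1+\ord_SR_j=A_Y(f^j_*\ord_S)$.

\begin{proposition}\label{rc}
Let $(X,f)$ be a sequence of rationally connected systems of dimension $n$ with $\lambda(f)<\mu$. Then either $f$ has an invariant fibration with rationally connected base and fibre, or $X$ has a bounded smooth model on which $R_j$ is bounded for every fixed $j$.
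\end{proposition}
\begin{proof}
We may assume $\mu\in\Q$. By Siu's inequality, $f^{N*}H\preceq\mu^NH$ for some $N$, which depends on the index. The divisor $M=\sum_{j<N}\mu^{-j}f^{j*}H$ is big and semiample on a smooth model $W$, and $f^*M\preceq\mu M$. Rescale $M$ so that $K_W+M$ is pseudo-effective and $K_W+M/2$ is not. By \cite{BDPP} and bend and break \cite[II.5.8]{Kol}, $W$ is covered by rational curves of $M$-degree at most $4n$.

Let $\mathbb L_s$ be the field of functions which are constant along the general member of every covering family of rational curves of $M$-degree at most $s$. These fields are algebraically closed in $\kk(X)$ and decrease with $s$. We have $f^*\mathbb L_{\mu s}\subset\mathbb L_s$ and $\mathbb L_{4n}\neq\kk(X)$. Counting transcendence degrees, we find $s\in[4n,4n\mu^n]$ with $\mathbb L_s=\mathbb L_{\mu s}$. This field is $f^*$-stable. General points of its general fibre are joined by chains of bounded length of such free curves \cite[IV.4.13]{Kol}. If $\mathbb L_s\neq\kk$, we are in the first case. Otherwise, smoothing the chains gives a very free curve of bounded $M$-degree.

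Let $B\sim2M$ be general, with smooth support and coefficients at most $1/20$. Proposition~\ref{model} gives $Y$ and $\Omega$. Every prime divisor $S$ over $W$ satisfies $A_\Omega(S)\geq19/20$ and $A_\Omega(S)+\ord_SB\geq1$. As $A_Y\leq CA_\Omega$, Lemma~\ref{approx} gives a bounded $Y'$ with $|A_\Omega-g|\leq A_\Omega/20$. Then $1+e_i\geq(19/20)^2$ for all $i$. So $g\geq(19/20)^2A_{Y'}$, and $A_\Omega\geq\frac34A_{Y'}$.

On $Y'$, put $\Gamma_j=\dv(f^{j*}\Omega)+f^{j*}B$. If $f^j_*\ord_S=e\ord_{S'}$, then
\[\ord_S\Gamma_j=e\big(A_\Omega(S')+\ord_{S'}B\big)-1,\qquad\ord_SR_j=eA_{Y'}(S')-1.\]
Distinguishing the cases $A_{Y'}(S')=1$ and $A_{Y'}(S')\geq2$, we get $R_j\leq2\Gamma_j$. Now $f^{j*}B\preceq2\mu^jM\preceq2\mu^j(K_W+B)$, and $K_{Y'}+B_{Y'}$ has bounded degree. Hence $\deg R_j\leq C\mu^j$.
\end{proof}

\subsection{Maps which are \'etale outside an invariant divisor}

Let $\mathcal F_d$ be the finite set of roots of non-zero integer polynomials whose degree and coefficients are at most $d$ in absolute value. Spectral radii of integer matrices of bounded size lie in some $\mathcal F_d$, provided that they are bounded. This subsection concerns a single system.

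\begin{proposition}\label{etale}
Let $(Y,f)$ be a system with $Y$ smooth of dimension $n$, $h^1(\mathcal O_Y)=0$ and $\lambda=\lambda(f)<\mu$. Let $D$ be a reduced divisor whose components are independent in $\Pic(Y)_\Q$. Assume that $R_1$ and $f^*D$ are supported on $D$. Then $\lambda\in\mathcal F_d$, where $d$ depends only on $n$, $\mu$, the Picard number of $Y$ and the number of strata of a log resolution of $(Y,D)$.
\end{proposition}

Put $U=Y\setminus D$ and $d_j=d_1(j)$. The generic point of each divisor of $U$ is mapped to the generic point of a divisor of $U$. So $f^*$ acts on $\Pic(U)$ compatibly with iteration, with spectral radius $\rho\leq\lambda$. We may therefore assume $\lambda>\max(1,\rho)$. Complete the components of $D$ to a basis of $\Pic(Y)_\Q$ by prime divisors $G_a$.

\emph{Skeleta.} A \emph{model} is a smooth projective $Y'\to Y$ with an snc divisor $D'=\sum D_i$, which contains the exceptional locus and the preimages of $D$ and the $G_a$. We require all intersections $D_\tau=\bigcap_{i\in\tau}D_i$ to be connected. If $D_\tau\neq\emptyset$, the monomial valuations along $D_\tau$ form a cone $\R_+^\tau$, also denoted by $\tau$. These cones form a complex $\Delta'$, with a retraction $r'$ from the space of valuations \cite[Section 4]{JM}. For $s$ regular outside $D'$ we have $r'v(s)\leq v(s)$, with equality for units. A subdivision of $\Delta'$ is a subcomplex of the complex $\Delta''$ of any higher model. For a high enough model, $r'f^j_*=r'f^j_*r''$, and this map is linear on the cones of $\Delta''$.

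For an effective divisor $E$ on $Y$,
\begin{equation}\label{lip}
v\mapsto v(E)\quad\text{is $C\deg(E)$-Lipschitz on the cones of }\Delta',
\end{equation}
with $C$ independent of $E$; compare \cite{BFJ}. Indeed, local coordinates at a general point of $D_\tau$ define a rational map to affine space. The local equation of $E$ divides the equation of its image, which has degree at most $C\deg E$. So the Newton polyhedron of $E$ is a summand of one whose vertices have size at most $C\deg E$.

\emph{Residues.} A logarithmic $p$-form $\xi$ on a model has a constant residue $\xi(\tau)$ along each oriented $p$-dimensional cone $\tau$. These residues define constant $p$-forms on all cones, and they are compatible with the linear maps induced by morphisms of models. For ordered $\kappa$ with $p-1$ elements, they satisfy
\begin{equation}\label{res}
\xi_\kappa:=\textstyle\sum_{i\notin\kappa}\xi(i,\kappa)\,D_i|_{D_\kappa}\equiv0.
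\end{equation}
Conversely, every solution of \eqref{res} comes from a logarithmic form, with poles only on the components that it involves. This is the description of the weight $2p$ part of $H^p$ in \cite{Del}.

Consider the logarithmic $p$-forms which are regular on $U$ and have integer residues. Let $\mathcal R^p$ be their group modulo the forms with zero residues. It does not depend on the model, its rank is at most the number of strata in the statement, and $f^*$ acts on it. Let $\rho_p$ be the spectral radius of this action. By \eqref{lip}, the linear pieces of $r'f^j_*$ have entries $O(d_j)$. Hence $\rho_p\leq\lambda^p$, and we may assume
\begin{equation}\label{small}
\rho_p<\lambda^p\qquad(1\leq p\leq n).
\end{equation}

\begin{lemma}\label{theta}
There is a homogeneous function $\theta$ on the quasi-monomial valuations with the following properties, for every model and every ample $H$ on it.
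\begin{itemize}
\item[(i)] We have $\theta\circ f_*=\lambda\theta$ and $\theta\circ r'\geq\theta$.
\item[(ii)] The function $\theta$ is positive somewhere on $\Delta'$, and only at valuations centred in $D$.
\item[(iii)] It is convex and Lipschitz on each cone.
\item[(iv)] For $0<|\tau|<n$ and almost every $v\in\tau$, we have $\sum_i\partial_i\theta(v)\,(D_i\cdot D_\tau\cdot H^{n-|\tau|-1})\geq0$. The sum is over the $D_i$ meeting $D_\tau$, with one-sided derivatives for $i\notin\tau$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $s_l\in\kk(Y)$ be a basis of sections of a very ample divisor $H_Y$. Write $f^{j*}H_Y=P_j+\dv u_j$, where $u_j\in\kk(Y)^*\otimes\Q$ and $P_j$ is a combination of our basis of divisors. The coefficients of $P_j$ are $O(d_j)$. Those along the $G_a$ are $O(\rho'^j)$ for any $\rho'\in(\rho,\lambda)$; call them $c_{j,a}$. Put
\[g_j(v)=\max_l\big(-v(u_j\,f^{j*}s_l)\big).\]
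Then $g_j(v)\leq v(P_j)$, with equality at the prime divisors of $Y$. Modulo our basis, write $f^*G_a=\dv\psi_a$. By independence, $u_{j+1}=f^*u_j\prod\psi_a^{c_{j,a}}$ up to a constant. Hence $g_j(f_*v)=g_{j+1}(v)+O_v(\rho'^j)$.

By \eqref{lip}, the functions $g_j/d_j$ are uniformly Lipschitz on $\Delta'$. By submultiplicativity, $\sum\lambda^{-j}d_j=\infty$. Let $\theta$ be a pointwise limit, along an ultrafilter as $t\downarrow\lambda$, of
\[\textstyle\sum_jt^{-j}g_j\Big/\sum_jt^{-j}d_j.\]
Then $\theta\circ f_*=\lambda\theta$. The same averages of the $P_j$ tend to a divisor $\Theta$ of degree $1$ supported on $D$. We have $\theta(v)\leq v(\Theta)$, with equality at the components of $D$. This gives (ii).

The functions $u_jf^{j*}s_l$ have powers which are regular outside $D'$. So $g_j$ is convex on cones and $g_j\circ r'\geq g_j$, which gives (i) and (iii). On $\Delta'$, a multiple of $g_j$ equals $g(v)=-v(s)$, for a general linear combination $s$ of these powers. At a generic $v\in\tau$, the initial coefficient of $s$ is a rational section of $\sum_{i\in\tau}\partial_ig(v)D_i|_{D_\tau}$. Its order along $D_i\cap D_\tau$ is $-\partial_ig(v)$ for $i\notin\tau$, and it has no other poles. So $g_j$ satisfies (iv). This passes to the limit by convexity. The derivatives with $i\in\tau$ converge almost everywhere. The others can only increase in the limit, and their coefficients are positive.
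\end{proof}

Let $O'=\{\theta>0\}\subset\Delta'$, and let $\Sigma$ be the complex of cones contained in $O'\cup\{0\}$. The link of $\Sigma$ has the same cohomology as $O'$. To see this, work in the link of $\Delta'$, and remove the simplices $\tau$ meeting $\mathcal Z=\{\theta\leq0\}$ in order of decreasing dimension. If the convex set $\mathcal Z\cap\tau$ meets the interior of $\tau$, then $\tau\setminus\mathcal Z$ retracts radially onto $\partial\tau\setminus\mathcal Z$. If not, it lies in a facet, and both of these sets are acyclic.

For $\tau\in\Sigma$ put $w_\tau=\int_\tau e^{-\theta}$, with $w_\emptyset=1$. Let $V^p$ be the space of those $\xi\in\mathcal R^p\otimes\R$ which vanish on the $p$-dimensional cones outside $\Sigma$, and for which the cochain $\tau\mapsto w_\tau\xi(\tau)$ on $\Sigma$ is closed.

\begin{lemma}\label{hodge}
The map $V^p\to\tilde H^{p-1}(O',\R)$ is bijective. The space $V^p$ does not depend on the model. For a higher model, $r'\colon O''\to O'$ is an isomorphism on real cohomology, inverse to the inclusion.
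\end{lemma}
\begin{proof}
Put $m_\tau=D_\tau\cdot H^{n-|\tau|}>0$. Give the augmented cochain complex of $\Sigma$ the inner product $\sum m_\tau c(\tau)c'(\tau)/w_\tau$. Write a cochain as $c(\tau)=w_\tau\xi(\tau)$, and extend $\xi$ by zero. Then $c$ is orthogonal to the coboundaries exactly when all divisors $\xi_\kappa$ in \eqref{res} have degree zero. So the elements of $V^p$ give harmonic cochains. Conversely, let $c$ be harmonic. We show that \eqref{res} holds. By Lemma~\ref{theta}(ii), this implies $\xi\in V^p$.

For $p=n$ the $D_\kappa$ are curves, and there is nothing to prove. Otherwise put
\[I=\textstyle\sum_{\kappa\in\Sigma,\,|\kappa|=p-1}w_\kappa\,(\xi_\kappa^2\cdot H^{n-p-1}).\]
By the Hodge index theorem, $I\leq0$, with equality only if \eqref{res} holds. For a cone $\varsigma=(i_0,\dots,i_p)$, let $a$ be the vector with entries $a_{i_l}=(-1)^l\xi(\varsigma\setminus i_l)$. It is supported on the $i$ with $\varsigma\setminus i\in\Sigma$. For such indices put
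\[b_{ij}=w_{\varsigma\setminus\{i,j\}}\quad(i\neq j),\qquad b_{ii}=\int_{\varsigma\setminus i}\partial_i\theta\,e^{-\theta},\qquad b_\varsigma(a)=\sum b_{ij}a_ia_j.\]
Expand $I$. The mixed terms add up to $-\sum_\varsigma m_\varsigma\sum_{i\neq j}b_{ij}a_ia_j$. The square terms add up to
\[\sum_\tau\xi(\tau)^2\sum_{i\in\tau}w_{\tau\setminus i}\,(D_i\cdot D_\tau\cdot H^{n-p-1}).\]
For $i\in\tau$ we have $w_{\tau\setminus i}=\int_\tau\partial_i\theta\,e^{-\theta}$. By Lemma~\ref{theta}(iv), the square terms are therefore at least $-\sum_\varsigma m_\varsigma\sum_ib_{ii}a_i^2$. Thus $I\geq-\sum m_\varsigma b_\varsigma(a)$.

Suppose $\varsigma\in\Sigma$. By Pr\'ekopa's theorem \cite{Pre}, the function $x\mapsto\int_\varsigma e^{-\theta(x+v)}dv$ is log-concave on $\varsigma$. By inclusion and exclusion, its expansion at $0$ is $w_\varsigma-\sum w_{\varsigma\setminus i}x_i+\frac12b_\varsigma(x)+o(|x|^2)$. Hence
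\[b_\varsigma(a)\leq\big(\textstyle\sum w_{\varsigma\setminus i}a_i\big)^2\big/w_\varsigma.\]
The right side vanishes because $c$ is closed. If $\varsigma\notin\Sigma$, apply this inequality to $\max(\theta,0)+\eta\sum v_i$ and let $\eta\downarrow0$. The denominator tends to infinity, because $\max(\theta,0)$ is Lipschitz and vanishes on a ray. The other terms converge. So again $b_\varsigma(a)\leq0$. Therefore $I=0$, which proves the first claim.

Summing over subcones shows that the space $V^p$ of a higher model is contained in that of $Y'$. On the other hand, $r'$ retracts $O''$ onto $O'$ by Lemma~\ref{theta}(i), so it is injective on cohomology. Comparing dimensions gives the other claims.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{etale}]
Put $T_j=r'f^j_*\colon O'\to O'$ and $T=T_1$. Then $\theta\circ T_j\geq\lambda^j\theta$. Choose a higher model with $r'f_*=r'f_*r''$. Since $r'\colon O''\to O''$ is the identity on cohomology, we get $T_j^*=(T^*)^j$ by induction.

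Let $\xi\in V^p$. Every rational cone in $O'\cup\{0\}$ is a union of cones of a higher model. By Lemma~\ref{hodge} and Stokes' formula, integration of $e^{-\theta}\xi$ is therefore a cocycle on all rational piecewise linear chains of $O'$. Its pullback by $T_j$ takes on $\tau\in\Sigma$ the value $\int_\tau e^{-\theta\circ T_j}f^{j*}\xi$. This is at most $\lambda^{-pj}w_\tau|(f^{j*}\xi)(\tau)|$ in absolute value, and tends to $0$ by \eqref{small}. So $(T^*)^j\to0$ on reduced cohomology. As $T^*$ is defined over $\Z$, it is nilpotent. Hence $T$ has Lefschetz number $1$.

Identify the link of $\Delta'$ with $\{A_Y=1\}$, and put $\bar T(v)=T(v)/A_Y(Tv)$. Take a fine triangulation of the link. Form a derived subdivision, choosing the new vertex of a simplex in $\mathcal Z$ whenever its interior meets $\mathcal Z$. Let $P_0$ and $P_1$ be the full subcomplexes on the vertices inside and outside $\mathcal Z$. By convexity $P_0\subset\mathcal Z$, and by construction $P_1\subset O'$. A point $x\in O'$ of the link can be written as $(1-s)x_0+sx_1$, with $x_i\in P_i$ and $s>0$. By convexity $\theta(x_1)\geq\theta(x)$, and $h(x)=x_1$ is a deformation retraction onto $P_1$. The Lefschetz theorem gives $v\in P_1$ with $h(\bar Tv)=v$. Then
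\[\theta(v)\geq\theta(\bar Tv)\geq\lambda\theta(v)/A_Y(Tv),\]
so $A_Y(Tv)\geq\lambda$. Letting the mesh tend to zero, we find $v\in\Delta'$ with
\[A_Y(v)=1,\qquad r'f_*v=\lambda'v,\qquad\lambda'\geq\lambda.\]

Now let the model vary. Comparing a rational volume form with its pullback gives a finite set $\mathcal A\subset\kk(Y)^*$, independent of the model, such that
\[\lambda'\leq A_Y(f_*v)\leq1+\textstyle\sum_{a\in\mathcal A}|v(a)|.\]
By \eqref{izumi}, $|v(a)|$ is at most the degree of the polar divisor of $a$. So a subnet of the pairs $(v,\lambda')$ converges pointwise. The limit $v$ is a valuation satisfying the same bound, and it is non-trivial because $\lambda>1$. Each function is a unit outside $D'$ on all high models, so $f_*v=\lambda'v$. Choose $a$ with $v(a)\neq0$. Then $\lambda'^j|v(a)|=|v(f^{j*}a)|=O(d_j)$, and so $\lambda'=\lambda$.

The value group of $v$ has rational rank at most $n$. Hence $\lambda$ is algebraic of degree at most $n$. Fix an integer $b>\mu^n$, and consider the $b^m$ functions $\prod_{j<m}(f^{j*}a)^{c_j}$ with $0\leq c_j<b$. They are sections of a single divisor of degree $O(\mu^m)$, so they span a space of dimension $O(\mu^{mn})$. Functions with distinct valuations are linearly independent. So for large $m$, two of ours have the same valuation. Thus $\lambda$ is a root of a non-zero integer polynomial with coefficients smaller than $b$ in absolute value. This bounds the leading coefficient and the roots of its minimal polynomial.
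\end{proof}

\subsection{The upper bounds}

\begin{theorem}\label{structure}
Let $\mathcal S$ be as in Theorem~\ref{upper}, with varieties of dimension $n$, and let $\mu>1$. There is $d$ such that every $f\in\mathcal S$ with $\lambda(f)<\mu$ satisfies one of the following.
\begin{itemize}
\item[(i)] $\lambda(f)\in\mathcal F_d$.
\item[(ii)] $\lambda(f)=\lambda(g)$ for a system $g$ of complexity at most $d$, which is either birationally conjugate to $f$ or of dimension less than $n$. If $f$ is birational, so is $g$.
\end{itemize}
\end{theorem}
\begin{proof}
It suffices to find $d$ for almost all terms of a sequence, since otherwise we could choose a counterexample for each $d$. We do this for all sequences of systems $(X,f)$ with $\lambda(f)<\mu$ in which $X$ is rationally connected or birational to a bounded variety. We use induction on $n$. By \eqref{product}, we are done if there is an invariant fibration whose base and fibre are each of one of these two kinds.

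If $X$ is rationally connected, Proposition~\ref{rc} applies. Otherwise take a bounded smooth model $Y$. Its maximal rationally connected fibration is invariant and has bounded base, so we may assume that $Y$ is not uniruled. Then $K_Y$ is pseudo-effective \cite{BDPP}, and $\deg R_j\leq\deg K_Y$. In both cases we are reduced to a bounded smooth $Y$ on which each $R_j$ is bounded.

Suppose $h^1(\mathcal O_Y)>0$. The Albanese map gives a bounded invariant fibration, unless it is generically finite. In that case take for $H$ the pullback of an ample divisor. Then $d_1(j)$ satisfies a monic integer recurrence, whose order is at most the Picard number of the Albanese variety. So (i) holds. Hence we may assume $h^1(\mathcal O_Y)=0$.

Let $\mathbb K$ be the function field of the limit of $Y$. Its elements are the bounded sequences of functions. Let $\mathbb L$ be the subfield of those $a$ for which $f^{j*}a$ is bounded for every fixed $j$. It is $f^*$-stable. It is algebraically closed in $\mathbb K$, since a root of a polynomial with bounded degree and bounded coefficients has a bounded polar divisor. If $\mathbb L=\mathbb K$, then $f$ is bounded and (ii) holds. If $\kk_\infty\neq\mathbb L\neq\mathbb K$, we have a bounded invariant fibration. So assume $\mathbb L=\kk_\infty$.

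Let $E$ be a component of some $R_l$. We claim that
\begin{equation}\label{pull}
f^{j*}E\leq2\deg(E)R_j+R_{j+l}.
\end{equation}
Let $S\subset Y$ be a prime divisor and $v=f^j_*\ord_S$. By \eqref{izumi}, $v(E)\leq\deg(E)(1+\ord_SR_j)$, which suffices if $S\subset R_j$. Otherwise $A_Y(v)=1$. Then either $v(E)=0$, or $v=\ord_E$ and $S\subset R_{j+l}$. This proves \eqref{pull}.

Consider the components of all the $R_l$, as divisors on the limit of $Y$. A relation between their classes would give a non-constant function with divisor supported on them. By \eqref{pull}, this function would lie in $\mathbb L$. So they are independent in the Picard group, and in particular finite in number. Let $D$ be their sum, a bounded divisor. By \eqref{pull}, $f^*D$ is supported on $D$. Proposition~\ref{etale} now gives (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
The ordinals below $\omega^{\omega^2}$ are closed under natural sums. By Theorem~\ref{structure} and Proposition~\ref{noether}, each set $\Lambda(\mathcal S)\cap[1,\mu)$ is therefore well ordered, of ordinal less than $\omega^{\omega^2}$. These sets are initial segments which exhaust $\Lambda(\mathcal S)$.
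\end{proof}

\begin{proposition}\label{three}
The ordinal of $\Lambda(\Bir(\PP^3))$ is $\omega^\omega$.
\end{proposition}
\begin{proof}
This set contains $\Lambda(\Bir(\PP^2))$, which is unbounded and has ordinal $\omega^\omega$ \cite{Bot}. We must show that its bounded parts have smaller ordinal. By Theorem~\ref{structure} and Proposition~\ref{noether}, it remains to treat birational systems $g$ of bounded complexity on surfaces. On an irrational ruled surface, $\lambda(g)=1$ by \eqref{product}. On a non-ruled surface, $g$ is an automorphism of the minimal model, and $\lambda(g)$ lies in some $\mathcal F_d$.

On a rational surface we show that $\lambda(g)\in\Lambda(\Bir(\PP^2))$. The map $g$ acts on the hyperbolic space of \cite[Sections 4 and 5]{BC} with translation length $\log\lambda(g)$. The field automorphism only permutes the exceptional classes. So $g$ acts as $w\pi$, where $w$ lies in a Weyl group of finite rank and $\pi$ is a permutation. Let $o$ be the class of a line. Replace $\pi$ by a finitely supported permutation $\pi_m$ such that $(w\pi_m)^jo=g^jo$ for $j\leq2m$. The translation length of any isometry $h$ lies between $\operatorname{dist}(o,h^2o)-\operatorname{dist}(o,ho)-C$ and $\operatorname{dist}(o,ho)$, with $C$ universal. Applied to $h=(w\pi_m)^m$, this shows that the spectral radius of $w\pi_m$ tends to $\lambda(g)$. These spectral radii lie in $\Lambda(\Bir(\PP^2))$ by \cite[Theorem 1.1]{Ueh}, and this set is closed by \cite[Theorem D]{BC}.
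\end{proof}

\section{Arithmetic properties of auxiliary power series}\label{arith}

We now define the numbers which Section~\ref{below} realises as dynamical degrees. Fix $r\geq1$.

\begin{definition}
A \emph{datum} $\mathcal D$ consists of pairs $(N_i,Z_i)$ for $1\leq i\leq r$. Either $N_i\geq2$ is an integer and $Z_i$ is a set of at most $N_i-1$ positive integers, or $N_i=\infty$ and $Z_i=\emptyset$. The datum is \emph{finite} if all $N_i$ are. Its \emph{rank} is the ordinal
\[\rk\mathcal D=\omega\cdot\#\{i\mid N_i=\infty\}+\textstyle\sum_{N_i<\infty}(N_i-1-|Z_i|).\]
Its \emph{pattern} is defined for $l\geq1$ as follows. We put $\varepsilon_i(l)=0$ if $l$ is not a multiple of $N_i$, $\varepsilon_i(l)=2$ if $l/N_i\in Z_i$, and $\varepsilon_i(l)=1$ otherwise.
\end{definition}

Put $G=1/(1-u)$ and
\[\alpha=\sum_i\sum_{l\geq1,\ \varepsilon_i(l)=0}u^l,\qquad\beta=\sum_i\sum_{l\geq1}(3-\varepsilon_i(l))u^{l-1},\]
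and consider the matrix
\[M(u)=\begin{pmatrix}6uG&6uG&12u\alpha+(60r-6)u+132ru^2G\\ G&0&12ruG\\ G&G&4u\beta+12ruG\end{pmatrix}.\]
It is nilpotent at $u=0$, and non-negative and irreducible for $0<u<1$. By the Perron--Frobenius theorem, its spectral radius increases strictly from $0$ to $\infty$ on $[0,1)$. Define $\lambda_{\mathcal D}$ by requiring that $M(1/\lambda_{\mathcal D})$ have spectral radius $1$.

\begin{lemma}\label{mono}
The number $\lambda_{\mathcal D}$ depends continuously on the pattern, for the product topology. It decreases strictly when the pattern is replaced by a different, termwise larger one.
\end{lemma}
\begin{proof}
The series $\alpha$ and $\beta$ have bounded coefficients, so they depend continuously on the pattern for each $u<1$. A larger pattern does not increase $\alpha$, and it strictly decreases $\beta$. By irreducibility, it strictly decreases the spectral radius of $M(u)$.
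\end{proof}

\begin{proposition}\label{ordinal}
Let $\Lambda_r$ be the set of the $\lambda_{\mathcal D}$ with $\mathcal D$ finite. For every datum $\mathcal D$ and every $\eta>0$, the set $\Lambda_r\cap(\lambda_{\mathcal D}-\eta,\lambda_{\mathcal D}]$ has a subset of order type $\omega^{\rk\mathcal D}$. In particular, $\Lambda_r$ has a subset of order type $\omega^{\omega r}$.
\end{proposition}
\begin{proof}
We use induction on the rank. A datum of rank $0$ is finite. If the rank is a successor, choose $i$ with $|Z_i|<N_i-1<\infty$, and define $\mathcal D_m$ by adding a large integer $m$ to $Z_i$. This lowers the rank by one. If the rank is $\omega q$ with $q\geq1$, define $\mathcal D_m$ by replacing one pair $(\infty,\emptyset)$ with $(m,\emptyset)$. The new rank is $\omega(q-1)+m-1$.

In both cases, Lemma~\ref{mono} shows that $\lambda_{\mathcal D_m}$ tends to $\lambda_{\mathcal D}$ and is strictly smaller. Pass to an increasing subsequence, and apply the induction hypothesis in the intervals between its terms. We obtain a set of order type $\sum_m\omega^{\rk\mathcal D_m}=\omega^{\rk\mathcal D}$.
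\end{proof}

The next lemma will let us prescribe the sets $Z_i$.

\begin{lemma}\label{trace}
Let $\Tr$ be the trace from $\C(\tau)$ to $\C(\tau^N)$, and put $h_m=\sum_{z=1}^m1/(z-\tau)$. For every set $Z$ of at most $N-1$ positive integers, there is $a\in\C(\tau)$ such that $\Tr(ah_m)=0$ if and only if $m\in Z$.
\end{lemma}
\begin{proof}
We claim that $h_{m_1},\dots,h_{m_N}$ are independent over $\C(\tau^N)$ whenever $m_1<\dots<m_N$. Their successive differences are sums of $1/(z-\tau)$ over consecutive blocks of integers. In the basis $1,\tau,\dots,\tau^{N-1}$, the element $1/(z-\tau)$ has coordinates $z^{N-1-p}/(z^N-\tau^N)$. At $\tau^N=0$, the determinant of the differences is thus a positive combination of Vandermonde determinants in points $z_1<\dots<z_N$. These all have the same sign, which proves the claim.

The trace form is non-degenerate. So inside the orthogonal complement of $\{h_m\mid m\in Z\}$, every other $h_m$ defines a hyperplane. Over the uncountable field $\C(\tau^N)$, countably many hyperplanes do not cover the space.
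\end{proof}

\section{Bounding from below}\label{below}

Fix a finite datum $\mathcal D$. Let $N=N_1\cdots N_r$, and let $\zeta$ be a primitive $N$-th root of unity. Put $\tau_i=t^{N/N_i}$ and $\zeta_i=\zeta^{N/N_i}$. Choose $a_i\in\C(\tau_i)$ by Lemma~\ref{trace} for $(N_i,Z_i)$. Let $e=\prod_{i=1}^r(y-i)$. Let $T,P,V\in\C(t)[y]$ be the polynomials of degree less than $3r$ with
\[T\equiv\tau_i,\qquad P\equiv a_i,\qquad V\equiv(\zeta_i-1)\tau_i\pmod{(y-i)^3}.\]
Define $f_{\mathcal D}(t,x,w,y)=(\zeta t,x',w',y')$ by
\begin{equation}\label{map}
\begin{aligned}
x'&=x+1+\frac1{e^3Q},&Q&=1+e^{15}w^6,\\
w'&=w+e^3x'+\frac{V+e^2}{e^3}+\frac P{e^2S},&S&=e^3x'-T,\\
y'&=y+\frac1{w'^4}.
\end{aligned}
\end{equation}
This is a composition of three shears and a rotation, so it lies in $\Bir(\PP^4)$. Near the plane $y=i$, the function $e^3x$ will count the periods of $\tau_i$, while $e^3w$ accumulates the traces of Lemma~\ref{trace}.

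\begin{proposition}\label{realise}
We have $\lambda(f_{\mathcal D})=\lambda_{\mathcal D}$.
\end{proposition}
\begin{proof}
Take a generic line in the $(x,w,y)$-space over $\C(t)$, and let $x_j,w_j,y_j$ be the functions on it obtained after $j$ steps. By \eqref{product}, $\lambda(f_{\mathcal D})$ is the growth rate of their degrees. Step $j$ leads from index $j$ to index $j+1$, and has the four denominators $e,Q,S,w'$, in this order.

A finite point of the line is \emph{born at step $j$} if this is the first step at which a denominator vanishes there. Its \emph{type} is the first such denominator, and its \emph{age} at step $j+l$ is $l$. Until then, the composition of the shears is a local isomorphism. The four denominators are squarefree and the line is generic. So the curve meets the zero set of that denominator transversally, at a generic point of a component. We claim that the orders of the poles are as follows. Each entry lists the values at ages $0,1,\dots$, with the last one repeated for ever.
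\[
\begin{array}{c|c|c|c}
\text{type}&Q&S&w'\\\hline
e,\text{ on }y=i&3\text{ if }l\geq1\text{ and }\varepsilon_i(l)=0,\text{ else }0&0&3-\varepsilon_i(l+1)\\
Q&-1,\ 6&1&1\\
S&0,\ 6&-1,\ 0&1\\
w'&0,\ 60r-6,\ 132r&0,\ 12r&-1,\ 12r\\
\text{point at infinity}&15r+6,\ 33r+6&3r+1&3r+1
\end{array}
\]

\emph{Type $e$.} Put $z=e^3x$ and $c=e^3w$. Both are $O(e^3)$ at birth. We have $Q=1+c^6/e^3$. If $c$ vanishes, then $Q=1+O(e^3)$, and $z$ increases by $1$ modulo $e^3$. If $c$ is a unit, then $Q$ has a triple pole, and $z$ is unchanged modulo $e^3$. In both cases $S$ is a unit, because $\tau_i$ is transcendental. Modulo $e^3$, the function $c$ increases by $V+eP/S+e^2$. As long as the result has order at most $2$, the function $w'$ has a pole and $y'=y+O(e^4)$. Then the change of $e$ does not affect these congruences.

Let $\tau=\zeta_i^j\tau_i$ be the value of $\tau_i$ at birth. By induction, at age $l\geq1$,
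\[c\equiv(\zeta_i^l-1)\tau+e\sum_{h=0}^{l-1}\frac{a_i(\zeta_i^h\tau)}{\lfloor h/N_i\rfloor+1-\zeta_i^h\tau}+le^2\pmod{e^3}.\]
This is a unit unless $l=mN_i$. In that case the first term vanishes, and the sum equals $\Tr(a_ih_m)$. So $c$ has order exactly $\varepsilon_i(l)$, which gives the first row.

\emph{Type $Q$.} Here $y$ is generic, and $x'$ acquires a simple pole. From then on, $x$ and $y$ keep their leading terms, and $w'$ has leading term $(l+1)e^3x'$.

\emph{Type $S$.} Again $y$ is generic. Since $P\neq0$, the function $w'$ acquires a simple pole, and it keeps its leading term afterwards. The value of $y$ stays constant, and the value of $x$ increases by $1$ at each step. At age $l\geq1$, the value of $S$ is $le^3$ plus a polynomial in $y$ of degree less than $3r$. So $S$ is a unit.

\emph{Type $w'$.} Here $x'$ is generic, and $y'$ acquires a pole of order $4$. So $e$ has a pole of order $4r$ from age $1$ on. The function $x$ stays a unit, with value increasing by $1$. The term $e^3x'$ dominates in $S$ and in $w'-w$, and these contributions do not cancel. At age $1$ we have $w$ of order $1$, which gives the entry $60r-6$.

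\emph{The point at infinity.} Here $x$ and $y$ have simple poles and keep their leading terms. The function $w'$ has leading term $(l+1)e^3x$. This completes the table.

Let $E_i,B,A,W\in\Z[[u]]$ count the births at each step, of the types $e$ (on $y=i$), $Q$, $S$ and $w'$ respectively. Each rational function on the line has as many zeros as poles. For $y_j-i$ this gives $GE_i=4uGW+G$, that is, $E_i=1+4uW$. For $Q$, $S$ and $w'$, the table gives
\begin{align*}
B&=6uG(B+A)+3\alpha(1+4uW)+\big((60r-6)u+132ru^2G\big)W+15r+6+(33r+6)uG,\\
A&=GB+12ruGW+(3r+1)G,\\
W&=G(B+A)+\beta(1+4uW)+12ruGW+(3r+1)G.
\end{align*}
So the column vector $\mathbf x=(B,A,W)$ satisfies $\mathbf x=M\mathbf x+\mathbf x_0$, where $\mathbf x_0$ converges and is positive on $[0,1)$. Since $M(0)$ is nilpotent, $\mathbf x=\sum_kM^k\mathbf x_0$. This converges at $u\in(0,1)$ exactly when $M(u)$ has spectral radius less than $1$. Hence $\mathbf x$ has radius of convergence $1/\lambda_{\mathcal D}$.

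The coefficients of $\mathbf x$ are bounded by a constant times the degrees of $x_j,w_j,y_j$ and their successors. Conversely, the table bounds the degrees of $y_j$, $w_{j+1}$ and $S$, and hence of $x_{j+1}$, by a constant times the partial sums of these coefficients. So the growth rate of the degrees is $\lambda_{\mathcal D}$.
\end{proof}

\begin{theorem}\label{lower}
For $n\geq4$, the ordinal of $\Lambda(\Bir(\PP^n))$ is at least $\omega^{\omega^2}$.
\end{theorem}
\begin{proof}
By Proposition~\ref{realise}, and by \eqref{product} applied to a product with the identity, this set contains $\Lambda_r$ for every $r$. By Proposition~\ref{ordinal}, its ordinal is at least $\sup_r\omega^{\omega r}=\omega^{\omega^2}$.
\end{proof}

Theorem~\ref{main} now follows from Theorem~\ref{upper}, Proposition~\ref{three}, Theorem~\ref{lower}, and \cite{Bot} for $n=2$.

\begin{remark}
Theorems~\ref{upper} and~\ref{lower} show that for $n\geq4$, the set of dynamical degrees of all dominant rational self-maps of $\PP^n$ also has ordinal $\omega^{\omega^2}$. For non-invertible maps of $\PP^3$, our results only place the ordinal between $\omega^\omega$ and $\omega^{\omega^2}$. The proof gives no explicit value for the constant in Theorem~\ref{structure}. It also leaves open whether the intermediate dynamical degrees are well ordered in general.
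\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{AX} M. Abboud, J. Xie, \emph{Dynamical degrees of twisted rational maps}, arXiv:2608.09275.
\bibitem{Amb} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. 67 (2004).
\bibitem{BDJ} J. Bell, J. Diller, M. Jonsson, \emph{A transcendental dynamical degree}, Acta Math. 225 (2020).
\bibitem{BDJK} J. Bell, J. Diller, M. Jonsson, H. Krieger, \emph{Birational maps with transcendental dynamical degree}, Proc. Lond. Math. Soc. 128 (2024).
\bibitem{BAB} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).
\bibitem{Bir} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{BC} J. Blanc, S. Cantat, \emph{Dynamical degrees of birational transformations of projective surfaces}, J. Amer. Math. Soc. 29 (2016).
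\bibitem{Bot} A. Bot, \emph{The ordinal of dynamical degrees of birational maps of the projective plane}, C. R. Math. 362 (2024), 117--134.
\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{A refinement of Izumi's theorem}, in: Valuation theory in interaction, EMS, 2014.
\bibitem{Dang} N.-B. Dang, \emph{Degrees of iterates of rational maps on normal projective varieties}, Proc. Lond. Math. Soc. 121 (2020).
\bibitem{DF} N.-B. Dang, C. Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. 194 (2021).
\bibitem{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem{DPS} J.-P. Demailly, T. Peternell, M. Schneider, \emph{Pseudo-effective line bundles on compact K\"ahler manifolds}, Internat. J. Math. 12 (2001).
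\bibitem{FJ} C. Favre, M. Jonsson, \emph{Eigenvaluations}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem{Gar} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).
\bibitem{HX} C. Hacon, C. Xu, \emph{Existence of log canonical closures}, Invent. Math. 192 (2013).
\bibitem{Hal} R. Halburd, \emph{Elementary exact calculations of degree growth and entropy for discrete equations}, Proc. R. Soc. A 473 (2017).
\bibitem{JM} M. Jonsson, M. Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).
\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.
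\bibitem{Pre} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973).
\bibitem{RR} J. F. Ritt, H. W. Raudenbush, \emph{Ideal theory and algebraic difference equations}, Trans. Amer. Math. Soc. 46 (1939).
\bibitem{Ueh} T. Uehara, \emph{Rational surface automorphisms with positive entropy}, Ann. Inst. Fourier 66 (2016).
\bibitem{Xie} J. Xie, \emph{Algebraic dynamics and recursive inequalities}, arXiv:2402.12678.
\end{thebibliography}

\end{document}
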